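\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{example}{Example}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
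\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ch}{\mathrm{C}}
\newcommand{\perf}{\mathrm{perf}}

\title{Torsors up to finite étale covers in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify torsors under split reductive groups over arbitrary affine schemes of characteristic $p>0$, up to finite étale covers. Two torsors become isomorphic on such a cover if and only if they have the same rational characteristic classes, and any prescribed classes are realized on some cover. As an application, let $X$ be a regular affine scheme over a field of characteristic $p$ and $X^\circ\subseteq X$ an affine open set. We prove that every torsor on $X^\circ$ under a connected affine algebraic group, smooth or not, extends to a finite cover of $X$ that is étale over $X^\circ$. For split reductive groups over normal affine varieties we determine the exact obstruction to such an extension.
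\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a torsor $P$ on a dense open subscheme $X^\circ$ of a normal integral scheme $X$. Following \cite{BKP} and \cite{Bas}, we say that $P$ \emph{étale extends} to $X$ if its pullback extends to some connected normal finite cover $Y\to X$ that is étale over $X^\circ$.

\begin{question}
Which torsors étale extend?
\end{question}

Bassan \cite{Bas} posed this question for arbitrary group schemes. He proved that unipotent torsors in characteristic $p$ étale extend when $X$ is a curve over an algebraically closed field, or the spectrum of a discrete valuation ring with perfect residue field. For other groups in higher dimension there are obstructions.

\begin{example}
Let $F$ be a field, $X=\Spec F[x,y,u,v]/(xy-uv)$ and $X^\circ=\{u\neq v\}$. The class group of $X$ is $\Z$, and $\Pic X=0$. Since $u-v$ is prime and $X^\circ$ is smooth, $\Pic X^\circ=\Z$. A generator $L$ extends to no finite cover of $X$: the norm of an extension would extend a positive power of $L$ to $X$.
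\end{example}

The obstruction here is the class of $L$ in $\Pic(X^\circ)\otimes\Q$, which no finite cover can destroy. This points to a more basic question.

\begin{question}
What remains of a torsor after passing to arbitrary finite étale covers?
\end{question}

Our main result answers it for split reductive groups over all affine schemes of characteristic $p$. For a ring $R$, let $K^{(d)}(R)$ be the part of $K_0(R)\otimes\Q$ of Adams weight $d$. If $R$ is smooth over a field, this is the rational Chow group in codimension $d$. Let $G$ be a split reductive group whose basic Weyl invariants have degrees $d_1,\dots,d_r$. A $G$-torsor $P$ over $R$ has characteristic classes $c_i(P)\in K^{(d_i)}(R)$, which for $\mathrm{GL}_n$ are the rational Chern classes.

\begin{thmA}[Theorem \ref{thm:main}]
Let $R$ be any $\FF_p$-algebra and $G$ a split reductive group.
\begin{enumerate}[label=(\roman*)]
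\item Two $G$-torsors over $R$ become isomorphic on a finite étale cover if and only if they have the same characteristic classes.
\item Any elements $\gamma_i\in K^{(d_i)}(R)$ become the characteristic classes of a $G$-torsor on a finite étale cover.
\end{enumerate}
In particular, if every finite étale cover of $\Spec R$ has a section, then
\[
H^1(R,G)\xrightarrow{\ \sim\ }K^{(d_1)}(R)\times\dots\times K^{(d_r)}(R).
\]
\end{thmA}

There is no condition on $p$, on the singularities of $R$, or on the dimension of $R$ compared with the rank of $G$. For instance, on the universal cover of an affine $\FF_p$-scheme, cancellation holds for vector bundles of every rank, and the top Chern class is the only obstruction to splitting off a trivial line bundle. The theorem fails over $\mathbb C$, where $\mathrm{SL}_3\to\mathrm{SL}_3/\mathrm{SL}_2$ is a nontrivial torsor over a simply connected affine variety with $K_0=\Z$. It also fails for nonaffine schemes, as $\cO(1)\oplus\cO(-1)$ on $\PP^1$ shows.

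Theorem A leads to extension theorems in every dimension.

\begin{thmB}[Theorem \ref{thm:regular}]
Let $F$ be a field of characteristic $p$ and $G$ a connected affine $F$-group scheme of finite type, not necessarily smooth. Let $X$ be a regular integral affine $F$-scheme and $X^\circ\subseteq X$ a nonempty affine open set. Then every $G$-torsor on $X^\circ$ étale extends to $X$.
\end{thmB}

The regularity of $X$, the connectedness of $G$ and the affineness of $X^\circ$ are all needed (Remark \ref{rem:sharp}). On singular varieties, the obstruction seen in the example is the only kind that occurs for reductive groups.

\begin{thmC}[Theorem \ref{thm:criterion}]
Let $X$ be a normal integral affine variety in characteristic $p$, $X^\circ\subseteq X$ a nonempty affine open set, and $P$ a torsor on $X^\circ$ under a split reductive group. The following are equivalent.
\begin{enumerate}
\item $P$ étale extends to $X$.
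\item The pullback of $P$ extends to some finite cover of $X$.
\item Each $c_i(P)$ is the restriction of an element of $K^{(d_i)}(X)$.
\end{enumerate}
\end{thmC}

We do not settle the extension problem for nonaffine $X$.

The earlier results closest to Theorem A concern isotrivial torsors, that is, torsors trivialized by a finite étale cover. Isotriviality of reductive torsors is known over semilocal rings \cite[XXIV, 4.1]{SGA3} and over Laurent polynomial rings in characteristic zero \cite{GP}. It is also known for vector bundles periodic under Frobenius \cite{LS}. Suslin \cite{Sus77} showed that a unimodular row becomes completable after extracting a root of one entry, which is a ramified operation. Achinger \cite{Ach} proved that connected affine $\FF_p$-schemes are $K(\pi,1)$, so that finite étale covers kill their higher étale cohomology with finite locally constant coefficients.

Our proof applies the obstruction theory of Morel \cite{Mor} and Asok--Fasel \cite{AF} to the map from $BG$ to a product of Eilenberg--Mac Lane spaces given by the characteristic classes. We show that the obstructions are torsion, using the work of Asok--Fasel--Hopkins \cite{AFH}, who treated spheres and $\mathrm{SL}_n$. We then kill them by combining Achinger's Bertini theorem with Suslin's rigidity argument \cite{Sus83,SV}. This step also uses Frobenius, which a moving lemma finally replaces by an étale cover. Over curves, finite étale multisections of smooth morphisms were studied by Tamagawa \cite{Tam}.

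\subsection*{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} defines characteristic classes and collects results on henselian pairs and $\A^1$-invariant sheaves.
\item Section \ref{sec:torsion} kills torsion cohomology classes by étale covers and Frobenius.
\item Section \ref{sec:moving} proves the moving lemma.
\item Section \ref{sec:rational} computes the rational $\A^1$-homotopy type of $BG$.
\item Section \ref{sec:main} proves Theorem A, and Section \ref{sec:extension} deduces Theorems B and C.
\item Section \ref{sec:consequences} gives consequences for isotriviality and vector bundles.
\end{itemize}

\section*{Notation and conventions}

We fix a prime $p$ and write $k=\overline{\FF}_p$. Rings are commutative, regular schemes are noetherian, and reductive groups are connected. Varieties are separated and of finite type over a field, which is $k$ in Sections \ref{sec:prelim}--\ref{sec:main}. Torsors are fppf torsors.

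A \emph{cover} is a finite surjective morphism. Thus an étale cover is always finite, and a syntomic cover is a finite flat surjective local complete intersection morphism. An \emph{admissible cover} is a flat cover between smooth affine $k$-varieties. Admissible covers are syntomic, preserve dimension, and are closed under composition. For a smooth affine variety $U$, the $k$-linear Frobenius $U^{(1/p)}\to U$ is admissible.

\section{Preliminaries and auxiliary results}\label{sec:prelim}

\subsection{Characteristic classes}
For every ring $R$ there is a natural ring grading
\[
K_0(R)\otimes\Q=\bigoplus_{d\geq0}K^{(d)}(R),
\]
where the Adams operation $\psi^m$ acts on $K^{(d)}$ by $m^d$; see \cite{Sou}. Each $K^{(d)}$ commutes with filtered colimits. We write $\ch_d(E)$ for the component in $K^{(d)}$ of the class of a vector bundle $E$. On a smooth variety, the Chern character identifies $K^{(d)}$ with $\CH^d\otimes\Q$.

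Pullback along an étale cover $\Spec R'\to\Spec R$ is injective on $K_0\otimes\Q$. Indeed, its composite with pushforward is multiplication by $[R']$, which is a rational unit because classes of rank zero are nilpotent.

Let $G$ be a split reductive group over $\FF_p$, with split maximal torus $T$ and Weyl group $W$. Put
\[
\cI_G=\Sym(X^*(T)\otimes\Q)^W.
\]
This is a polynomial ring on homogeneous generators of degrees $d_1,\dots,d_r$. For a representation $V$ with weights $\lambda_j$, put $\ch_d(V)=\sum_j\lambda_j^d/d!\in\cI_G$.

\begin{lemma}\label{lem:classes}
The elements $\ch_d(V)$ span $\cI_G$. For every $G$-torsor $P$ over an $\FF_p$-algebra $R$, there is a unique graded ring homomorphism
\[
c_P\colon\cI_G\to K_0(R)\otimes\Q
\]
such that $c_P(\ch_d(V))=\ch_d(P\times^GV)$ for all $V$ and $d$. It is functorial in $R$ and $G$.
\end{lemma}
\begin{proof}
The rational representation ring of $G$ is $\Q[X^*(T)]^W$. The substitution $e^\lambda\mapsto\exp(\lambda)$ identifies its completion at the augmentation ideal with $\prod_d\cI_G^d$, and $\psi^m$ acts on the $d$-th factor by $m^d$. This gives the first assertion.

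The ring homomorphism $V\mapsto[P\times^GV]$ commutes with Adams operations. It kills a power of the augmentation ideal, which is finitely generated and maps to nilpotent elements. So it extends to the completion and sends $\cI_G^d$ to $K^{(d)}(R)$. Uniqueness and functoriality follow from the first assertion.
\end{proof}

The classes $c_i(P)$ of the introduction are the values of $c_P$ on a fixed system of homogeneous generators.

\subsection{Henselian pairs}
We use the following standard facts; see \cite[\S2.1]{BC}.

\begin{proposition}\label{prop:hensel}
Let $(R,I)$ be a henselian pair. Then $Z(R)\to Z(R/I)$ is surjective for every smooth affine $R$-scheme $Z$. The maps $K_0(R)\to K_0(R/I)$ and $H^1(R,G)\to H^1(R/I,G)$, for $G$ split reductive, are bijective.
\end{proposition}

Suppose that $U$ is affine and $V\subseteq\A^n_U$ is closed. The henselization along $V$ is the limit of the affine étale neighborhoods of $V$. Hence any $U$-morphism from $V$ to a smooth affine $U$-scheme extends to such a neighborhood. The same holds for $G$-torsors and for equalities in $K_0\otimes\Q$.

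\subsection{Strictly invariant sheaves}
In this subsection, sheaves are Nisnevich sheaves of abelian groups on smooth $k$-varieties, and their cohomology is always Nisnevich cohomology. A sheaf $M$ is \emph{strictly invariant} if all the functors $H^i(-,M)$ are $\A^1$-invariant. Its contraction is
\[
M_{-1}(U)=\ker\big(M(U\times\Gm)\to M(U\times\{1\})\big).
\]

\begin{proposition}[Morel \cite{Mor}]\label{prop:morel}\leavevmode
\begin{enumerate}
\item Strictly invariant sheaves are closed under kernels, cokernels, extensions and filtered colimits, and contraction is exact on them. The homotopy sheaves $\pi_n$, $n\geq2$, of an $\A^1$-local space are strictly invariant.
\item If $M$ is strictly invariant, then $H^*(U,M)$ is the cohomology of the Cousin complex. Its term of degree $i$ is the sum of the groups $H^i_x(U,M)\cong M_{-i}(k(x))$ over the points $x$ of codimension $i$.
\item For $n\geq1$, the Milnor--Witt sheaf $\KMW_n$ is the free strictly invariant sheaf on $\Gm^{\wedge n}$. In particular $\Hom(\KMW_n,M)=M_{-n}(k)$.
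\end{enumerate}
\end{proposition}

A \emph{homotopy module} is a sequence $N=(N_n)_{n\in\Z}$ of strictly invariant sheaves with isomorphisms $N_n\cong(N_{n+1})_{-1}$. Examples are the shifts of $\KM_*$ and $\KMW_*$. Homotopy modules form an abelian category, and each is a $\KMW_*$-module. In particular there is a Hopf operator $\eta\colon N_{n+1}\to N_n$. Since $-1$ is a square in $k$, we have $2\eta=0$.

\begin{proposition}\label{prop:modules}\leavevmode
\begin{enumerate}
\item If $\eta$ acts as zero on a homotopy module $N$, then each $H^i(-,N_0)$ is a homotopy invariant presheaf with transfers.
\item Suppose that $p\neq2$ and that the homotopy module $N$ is generated by $N_0$. For $n\geq0$ and a finitely generated field $K/k$, the group $N_n(K)$ is generated by transfers, from finite extensions $L/K$, of elements $[a_1]\cdots[a_n]s$ with $a_j\in L^\times$ and $s\in N_0(L)$.
\item For every strictly invariant sheaf $M$, there are a homotopy module $N$ and a morphism $N_0\to M$ whose third contraction is an isomorphism.
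\end{enumerate}
\end{proposition}
\begin{proof}
In (1), $N_0$ has transfers by Déglise \cite{Deg}, and \cite[13.4 and 13.8]{MVW} apply.

In (2), $N$ is a quotient of a sum of modules $\underline\pi_0(\Sigma^\infty X_+)_*$ with $X$ smooth. By Ananyevskiy--Neshitov \cite{AN}, the group $\underline\pi_0(\Sigma^\infty X_+)_n(K)$ is generated by Milnor--Witt correspondences from $\Spec K$ to $X\times\Gm^n$. These are sums of transfers from closed points, and give elements of the stated form.

Part (3) follows by applying \cite[Conjecture 6.10]{BY} in weight three to the $3$-effective cover of $M$. In weights at least three, that conjecture is a theorem of Bachmann over every perfect field \cite[\S4]{Bac}.
\end{proof}

\section{Killing torsion classes over smooth affine varieties}\label{sec:torsion}

The basic result of this section is a global form of Suslin's rigidity theorem.

\begin{theorem}\label{thm:rigidity}
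Let $\Phi$ be a homotopy invariant presheaf with transfers on smooth $k$-varieties, killed by a prime $\ell\neq p$, with $\Phi(k)=0$. If $U$ is smooth and affine, then every $\alpha\in\Phi(U)$ vanishes on an étale cover of $U$.
\end{theorem}

We need two results from \cite[Sections 3 and 5]{Ach}. The first is a variant of a theorem of Kedlaya \cite{Ked}.

\begin{proposition}[Achinger]\label{prop:achinger}\leavevmode
\begin{enumerate}
\item An affine $k$-variety with an étale map to $\A^n$ has a finite étale map to $\A^n$.
\item Let $\mathcal L$ be a locally constant constructible $\FF_\ell$-sheaf on $\A^n$, with $n\geq1$ and $\ell\neq p$. After an automorphism of $\A^n$, all the direct images $R^j\mathrm{pr}_*\mathcal L$ under the projection $\mathrm{pr}\colon\A^n\to\A^{n-1}$ are locally constant.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Embed $U$ in $\A^n$. By Proposition \ref{prop:hensel}, some affine étale neighborhood of $U$ retracts onto $U$. An étale cover of this neighborhood that kills the pullback of $\alpha$ restricts to an étale cover of $U$ that kills $\alpha$. By Proposition \ref{prop:achinger}(1), we may therefore assume that $U$ is connected and has a finite étale map $\pi\colon U\to\A^n$. We argue by induction on $n$. The case $n=0$ is the hypothesis $\Phi(k)=0$.

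Apply Proposition \ref{prop:achinger}(2) to $\pi_*\FF_\ell$, and write $\A^n=S\times\A^1$ in the resulting coordinates. Then $q\colon U\to S$ is a smooth affine relative curve, and the sheaves $R^jq_*\FF_\ell$ are locally constant. As $U$ and $S$ are smooth, Verdier duality shows that the sheaves $R^jq_!\mu_\ell$ are locally constant too. Moreover $q_!\mu_\ell=0$.

Put $U_0=\pi^{-1}(S\times\{0\})$, which is finite étale over $S$. Each connected component of a geometric fibre of $q$ is an étale cover of $\A^1$, and therefore meets $U_0$. Choose a connected étale cover $U'\to U$ such that $U_0\times_SU'$ is a disjoint union of copies of $U'$. The curve
\[
C=U\times_SU'\longrightarrow U'
\]
has a section $\delta$ given by the map $U'\to U$. Choose a section $\sigma$ contained in $U_0\times_SU'$ which lies in the same component as $\delta$ over one geometric point $z$ of $U'$.

Let $\overline C$ be the base change to $U'$ of the normalization of $S\times\PP^1$ in $U$. It is normal, because $U'\to S$ is smooth. The boundary $\partial=\overline C\setminus C$ lies in an affine open set, namely the preimage of $\PP^1\setminus\{0\}$. So $j\colon C\hookrightarrow\overline C$ is a good compactification. By the theorem of Suslin--Voevodsky \cite[7.5 and 7.16]{MVW}, there is a bilinear pairing
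\[
\Pic(\overline C,\partial)\times\Phi(C)\longrightarrow\Phi(U')
\]
under which the class of a section acts by pullback along that section.

The Kummer sequence gives an injection
\[
\Pic(\overline C,\partial)/\ell\hookrightarrow H^2_{\text{ét}}(\overline C,j_!\mu_\ell)=H^2_{\text{ét}}(U',Rq_!\mu_\ell).
\]
Let $\xi$ be the image of $[\delta]-[\sigma]$. The stalk of $R^2q_!\mu_\ell$ at $z$ has a basis indexed by the components of $C_z$, and a point maps to the basis vector of its component. Thus the image of $\xi$ in $H^0(U',R^2q_!\mu_\ell)$ vanishes at $z$. By local constancy it vanishes everywhere. Hence $\xi$ comes from $H^1_{\text{ét}}(U',R^1q_!\mu_\ell)$. A class in this group is a torsor under a finite étale group scheme, so it dies on an étale cover.

After enlarging $U'$, the class $[\delta]-[\sigma]$ is therefore divisible by $\ell$. Since $\ell\Phi=0$, the class $\alpha|_{U'}$ is the pullback of $\alpha|_{U_0}$ along the map $U'\to U_0$ given by $\sigma$. By induction, $\alpha|_{U_0}$ dies on an étale cover of $U_0$. The pullback of that cover to $U'$ kills $\alpha$.
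\end{proof}

\begin{corollary}\label{cor:chow}
Let $U$ be smooth and affine, $i\geq1$, and $m$ prime to $p$. Every element of $\CH^i(U)$ becomes divisible by $m$ on an étale cover.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:rigidity} to $\CH^i/\ell$, once for each prime factor $\ell$ of $m$, counted with multiplicity.
\end{proof}

For $p$-torsion we use Frobenius.

\begin{lemma}\label{lem:frob}
Let $M$ be strictly invariant and killed by $p$. For $U$ smooth and $i\geq1$, pullback along $U^{(1/p)}\to U$ is zero on $H^i(U,M)$.
\end{lemma}
\begin{proof}
Frobenius is a homeomorphism, so it induces a map of Cousin complexes. It suffices to show that this map is zero on $H^i_x(U,M)$ for each $x$ of codimension $i$.

Shrink $U$ around $x$ so that the closure $Y$ of $x$ is smooth, and so that $Y\subseteq U$ and $Y\times\{0\}\subseteq Y\times\A^i$ have a common étale neighborhood. By excision and the functoriality of Frobenius, we may replace $U$ by $Y\times\A^i$. Then
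\[
H^i_{Y\times\{0\}}(Y\times\A^i,M)=\Hom\big(\Z(Y)\otimes\widetilde\Z(\Gm)^{\otimes i},M\big)
\]
in the $\A^1$-derived category, and Frobenius acts on each factor $\widetilde\Z(\Gm)$ through $t\mapsto t^p$. This endomorphism of $\widetilde\Z(\Gm)$ is determined by the symbol $[t^p]\in\KMW_1(\Gm)$. Since $-1$ is a square, $[t^p]=p[t]$ by \cite[Lemma 3.14]{Mor}. So the endomorphism is multiplication by $p$, and the pullback is zero.
\end{proof}

\begin{definition}
A strictly invariant sheaf $M$ is effaceable in degree $i$ if, for every smooth affine $U$, every class in $H^i(U,M)$ vanishes on an admissible cover.
\end{definition}

This property is preserved by extensions and filtered colimits.

\begin{proposition}\label{prop:efface}
Let $M$ be a strictly invariant torsion sheaf.
\begin{enumerate}
\item If $M=N_0$ for a homotopy module $N$, then $M$ is effaceable in all degrees $i\geq1$.
\item In general, $M$ is effaceable in all degrees $i\geq3$.
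\item If $M$ is a quotient of a sheaf as in \textup{(1)}, then $M$ is effaceable in degree $2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The sheaf $N_0$ is the union of its $m$-torsion subsheaves. Filtering these, we may assume that $N$ is killed by a prime $\ell$. If $\ell=p$, use Lemma \ref{lem:frob}. If $\ell\neq p$ and $\eta$ acts as zero, use Proposition \ref{prop:modules}(1) and Theorem \ref{thm:rigidity}. As $2\eta=0$, this leaves only the case $\ell=2\neq p$.

Replace $N$ by the submodule generated by $N_0$, and filter it by the submodules $\eta^nN$. The graded pieces are killed by $\eta$, so they have already been treated. Let $K/k$ be finitely generated of transcendence degree less than $n$. By Proposition \ref{prop:modules}(2), the group $(\eta^nN)_0(K)$ is generated by transfers of elements
\[
\eta^n[a_1]\cdots[a_n]s=(\langle a_1\rangle-1)\cdots(\langle a_n\rangle-1)s
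\]
from finite extensions $L/K$. These elements vanish, because $n$-fold Pfister forms over $L$ are hyperbolic by the Tsen--Lang theorem. Thus $(\eta^nN)_0$ is zero on all smooth varieties of dimension less than $n$, and so is its cohomology. Since covers preserve dimension, only finitely many steps of the filtration matter for a given $U$.

(2) Again we may assume that $M$ is killed by a prime $\ell$. Take $N_0\to M$ as in Proposition \ref{prop:modules}(3). Contraction is exact, so $N_0/\ell\to M$ is also an isomorphism after three contractions. The induced map of Cousin complexes is an isomorphism in degrees at least $3$. Hence $H^i(U,N_0/\ell)\to H^i(U,M)$ is surjective for $i\geq3$, and (1) applies.

(3) Let $M'$ be the kernel of the given surjection $N_0\to M$. Apply (1) and (2) to the outer terms of the exact sequence $H^2(U,N_0)\to H^2(U,M)\to H^3(U,M')$.
\end{proof}

\section{Replacing syntomic covers by étale covers}\label{sec:moving}

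The covers produced by Proposition \ref{prop:efface} may be inseparable. The following theorem lets us exchange them for étale ones.

\begin{theorem}\label{thm:moving}
Let $U$ be an affine $k$-scheme of finite type and $Z\to U$ a smooth affine morphism. If $Z$ has a section over a syntomic cover of $U$, then it has a section over an étale cover of $U$.
\end{theorem}

We first treat complete intersections. The proof combines Zariski's argument for semiampleness with the device, used in \cite{Ked,Tam}, of perturbing an equation by $p$-th powers.

\begin{lemma}\label{lem:moving}
Let $C$ be an affine scheme étale over $\A^n_U$. Suppose that the zero scheme $V$ of $f_1,\dots,f_n\in\cO(C)$ is a cover of $U$. Then some locally closed subscheme of $C$ is an étale cover of $U$.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_n$ be the coordinates, and take differentials relative to $U$. Consider the condition
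\[
(*_j)\qquad\det(\partial f_\mu/\partial x_\nu)_{\mu,\nu\leq j}\ \text{ is invertible on }V.
\]
Condition $(*_0)$ is empty, and $(*_n)$ says that $V$ is étale over $U$. Assuming $(*_{j-1})$, we shrink $C$ and change $f_j$ so that the new zero scheme is a cover satisfying $(*_j)$.

\emph{Step 1: a proper curve.} After replacing $C$ by a principal open neighborhood of $V$, the map $(f_1,\dots,f_n)\colon C\to\A^n_U$ is quasi-finite. It is then flat, since both sides are smooth over $U$ of relative dimension $n$. Let $D\subseteq C$ be the zero scheme of the $f_\mu$ with $\mu\neq j$, and put $y=f_j$. Then $y\colon D\to\A^1_U$ is quasi-finite and flat. By Zariski's main theorem, $D$ is open in a scheme $\overline D$ finite over $\PP^1_U$. Since $V$ is finite over $U$, it is closed in $\overline D$. It is thus an effective Cartier divisor on $\overline D$, with equation $y$ on $D$.

Let $\cJ$ be a coherent ideal on $\overline D$ whose zero set misses $V$. As $V$ is affine, the maps $H^1(\cJ((m-1)V))\to H^1(\cJ(mV))$ are surjective. These groups are finite modules over the noetherian ring $\cO(U)$, so the maps are bijective for large $m$. Consequently, for fixed $e$ and all large $m$, the map
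\begin{equation}\label{eq:polar}
H^0(\overline D,\cJ(mV))\longrightarrow\cO(D)/(y^e),\qquad h\longmapsto y^mh,
\end{equation}
is surjective.

\emph{Step 2: the new equation.} By \eqref{eq:polar} with $\cJ=\cO$ and $e=p+2$, there are a positive multiple $m$ of $p$, a section $h$ of $\cO(mV)$ and a function $g\in\cO(C)$ such that
\[
y^mh=1+y^pw\ \text{ on }D,\qquad\text{where }w=x_j+y^2g.
\]
Let $\Delta$ be the Jacobian determinant of $(f_1,\dots,f_{j-1},w)$ with respect to $(x_1,\dots,x_j)$. Since $dw=dx_j$ along $V$, condition $(*_{j-1})$ shows that the open set $C'=\{\Delta\neq0\}$ contains $V$.

Now let $\cJ$ be the ideal of the closed set $\overline D\setminus(D\cap C')$. By \eqref{eq:polar}, there are $l>0$, a section $a$ of $\cJ(lV)$ and $b\in\cO(C)$ such that $y^la=b$ on $D$ and $b=1$ on $V$. Let $V'\subseteq\overline D$ be the zero scheme of the section
\[
s=1+a^ph\in H^0\big(\overline D,\cO((pl+m)V)\big).
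\]
At points outside $D\cap C'$ we have $a=0$ and $s=1$. So $V'$ lies in $D\cap C'$, where it is cut out by
\[
f_j'=y^{pl+m}+b^p(1+y^pw).
\]
Thus $V'$ is the zero scheme in $C'$ of the system obtained by replacing $f_j$ with $f_j'$.

\emph{Step 3: verification.} The scheme $V'$ is proper and affine over $U$, hence finite. Let $u\in U$. By flatness of $y$, the fibre $\overline D_u$ contains a complete integral curve meeting $V_u$. The bundle $\cO(V)$ has positive degree on this curve, so $s$ has a zero on it. Hence $V'\to U$ is surjective.

At a point of $D$ where $y=0$, we have $f_j'=1$. So $y$ is invertible on $V'$, and the equation $f_j'=0$ shows that $b$ is invertible there too. Finally $df_j'=(by)^p\,dw$. The determinant in $(*_j)$ is therefore $(by)^p\Delta$, which is invertible on $V'$.
\end{proof}

To reduce to this case we must trivialize a conormal bundle. Below, $\Fr$ is the absolute Frobenius.

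\begin{lemma}\label{lem:lang}
Let $V$ be an affine $k$-scheme and $\nu\in K_0(V)$ a class of rank zero. On some étale cover of $V$, there is a vector bundle $E$ with $\nu=[\Fr^*E]-[E]$.
\end{lemma}
\begin{proof}
The class $\nu$ is pulled back from a class of rank zero on a scheme of idempotent matrices. So we may assume that $V$ is a smooth affine variety. Filter $K_0(V)$ by codimension of support. This filtration is preserved by $\Fr^*$ and by étale pullback. Its $i$-th graded piece is a quotient of $\CH^i(V)$. Frobenius acts on it by $p^i$, because $\cO_x/\mathfrak m_x^{[p]}$ has length $p^i$ at a point $x$ of codimension $i$.

Suppose that $\nu$ lies in step $i\geq1$ of the filtration. By Corollary \ref{cor:chow}, on an étale cover there is a class $e$ in step $i$ with $\nu\equiv(p^i-1)e\equiv\Fr^*e-e$ modulo step $i+1$. Repeating this until $i>\dim V$, we obtain $\nu=\Fr^*e'-e'$ on an étale cover. As the cover is affine, $e'$ differs from the class of a vector bundle by an integer.
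\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
Let $V\to U$ be a syntomic cover with a $U$-morphism $V\to Z$. The class $\nu\in K_0(V)$ of the cotangent complex of $V/U$ has rank zero, and its formation commutes with étale covers of $V$. By Lemma \ref{lem:lang}, we may assume that $\nu=[\Fr^*E]-[E]$.

The scheme $V_1=\Spec\big(\Sym(E)/(e^p:e\in E)\big)$ is a syntomic cover of $V$, whose cotangent complex has class $[E]-[\Fr^*E]$. Replacing $V$ by $V_1$, we may thus assume that $\nu=0$.

Embed $V$ in $\A^n_U$. The conormal bundle is stably free, and it becomes free after increasing $n$. By Proposition \ref{prop:hensel}, the map $V\to Z$ extends to an affine étale neighborhood $C$ of $V$. By Nakayama's lemma, after shrinking $C$ the ideal of $V$ is generated by $n$ elements. Lemma \ref{lem:moving} gives an étale cover of $U$ mapping to $C$, and hence to $Z$.
\end{proof}

\section{Computing the rational homotopy type of $BG$}\label{sec:rational}

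In this section $G$ is a simply connected semisimple group over $k$, so that all $d_i\geq2$. Spaces are Nisnevich sheaves of spaces on smooth $k$-varieties. Let $\cB$ be the $\A^1$-localization of $BG$. We recall two facts about it.

\begin{itemize}
\item For $U$ smooth and affine, $[U,\cB]$ is the set of isomorphism classes of Nisnevich locally trivial $G$-torsors on $U$ \cite[Theorem 4.1.3]{AHW}.
\item The group $G$ is $\A^1$-connected, and $\pi_1^{\A^1}(G)$ is a finite sum of copies of $\KM_2$ and $\KMW_2$ \cite[Theorem 1]{MS}. Hence $\cB$ is simply connected, with $\pi_2\cB=\pi_1^{\A^1}(G)$ \cite[Chapter 6]{Mor}.
\end{itemize}

By Lemma \ref{lem:classes}, there are representations $V_i$ such that the elements $\ch_{d_i}(V_i)$ freely generate $\cI_G$. The Chern characters of the associated bundles define a pointed map
\[
c\colon\cB\longrightarrow\cK=\prod_{i=1}^rK(\Q(d_i),2d_i).
\]
The space $\cK$ is $\A^1$-local and simply connected. The set $[U,\cK]=\prod_i\CH^{d_i}(U)\otimes\Q$ is identified with the set of graded ring homomorphisms $\cI_G\to K_0(U)\otimes\Q$, and $c$ sends $P$ to $c_P$.

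\begin{theorem}\label{thm:rational}
The map $c$ induces isomorphisms $\pi_n\cB\otimes\Q\cong\pi_n\cK$ for all $n\geq2$.
\end{theorem}

Let $\mathbf D$ be the $\A^1$-localization of the derived category of Nisnevich sheaves of $\Q$-vector spaces, without transfers. Write $\Ch(-)$ and $\widetilde\Ch(-)$ for the chains and reduced chains of a space, viewed in $\mathbf D$. The functor $\Ch$ preserves colimits and takes finite products to tensor products. Put $S_a=\widetilde\Ch(\Gm^{\wedge a})$, and let $\mathbf T\subseteq\mathbf D$ be the triangulated subcategory generated by the $S_a$ with $a\geq1$.

Since the higher $K$-groups of $k=\overline\FF_p$ are torsion,
\begin{equation}\label{eq:point}
H^b(k,\Q(a))=0\quad\text{unless }a=b=0.
\end{equation}

\begin{lemma}\label{lem:cells}
If $E\in\mathbf T$ and $\Hom(E,\Q(a)[b])=0$ for all $a$ and $b$, then $E=0$.
\end{lemma}
\begin{proof}
By Morel's connectivity theorem, $\Hom(S_b[m],S_a)=0$ for $m<0$. By Proposition \ref{prop:morel}(3), $\Hom(S_b,S_a)=K^{MW}_{a-b}(k)\otimes\Q$, which is $\Q$ if $a=b$ and zero otherwise. So finite sums of the $S_a$ form a semisimple category of graded vector spaces.

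The vanishing for $m<0$ gives cellular approximation, as for CW complexes. Thus $E$ has a finite increasing filtration whose $m$-th quotient is $E_m[m]$, with $E_m$ a finite sum of objects $S_a$. By \eqref{eq:point}, the group $\Hom(S_b[m],\Q(a)[a])$ is $\Q$ if $(b,m)=(a,0)$ and zero otherwise. Hence the motivic cohomology of $E$ is dual to the homology of the cellular complex $E_\bullet$, which is therefore acyclic. Its lowest differential is then split surjective, so the lowest cells cancel against cells of the next dimension. Induction on the number of cells gives $E=0$.
\end{proof}

\begin{lemma}\label{lem:loop}
The map of group objects $\phi\colon G\to\Omega\cK$ induced by $c$ gives an isomorphism $\Ch(G)\to\Ch(\Omega\cK)$.
\end{lemma}
\begin{proof}
Asok--Fasel--Hopkins \cite[\S5]{AFH} prove that the fundamental class
\[
\A^d\setminus\{0\}\to K(\Z(d),2d-1)
\]
is a rational $\A^1$-equivalence over any field that is not formally real. Hence $\Ch(\Omega\cK)\cong\bigotimes_i(\Q\oplus S_{d_i}[d_i-1])$. In particular $\widetilde\Ch(\Omega\cK)\in\mathbf T$. By \eqref{eq:point}, the rational motivic cohomology of $\Omega\cK$ has as a basis the square-free monomials in its $r$ tautological classes.

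Each Bruhat cell of $G$ is the product of $T$ with an affine space, and has trivial normal bundle. Homotopy purity gives $\widetilde\Ch(G)\in\mathbf T$. The same stratification and \eqref{eq:point} show that, for $\ell\neq p$, the cycle map
\[
\bigoplus_aH^*(G,\Q(a))\otimes\Q_\ell\longrightarrow H^*_{\text{ét}}(G,\Q_\ell)
\]
is an isomorphism, once $\Q_\ell(1)$ is trivialized.

By Borel's transgression theorem \cite[8.2]{Del}, we have $H^*_{\text{ét}}(BG,\Q_\ell)=\cI_G\otimes\Q_\ell$, and $H^*_{\text{ét}}(G,\Q_\ell)$ is the exterior algebra on the cohomology suspensions of homogeneous free generators of $\cI_G$. Cohomology suspension is pullback along $\Sigma G\to BG$, so it commutes with the cycle map. The pullbacks under $\phi$ of the tautological classes are the suspensions of the $\ch_{d_i}(V_i)$. Thus $\phi$ is an isomorphism on rational motivic cohomology, and Lemma \ref{lem:cells} applies to the cone of $\Ch(\phi)$.
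\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Taking bar constructions in Lemma \ref{lem:loop} shows that $\Ch(\cB)\to\Ch(\cK)$ is an isomorphism. Let $E$ be the complex of sheaves of relative rational chains of $(\cK,\cB)$, before $\A^1$-localization. Then every map from $E$ to an $\A^1$-local complex is zero in the derived category.

Suppose that $M=\pi_n(\cK,\cB)\otimes\Q$ is nonzero, with $n$ minimal. Both spaces are simply connected, so the rational relative Hurewicz theorem applies on stalks. It identifies the lowest homology sheaf of $E$ with $M$, in degree $n$. This gives a nonzero map $E\to M[n]$. But $M$ is strictly invariant by Proposition \ref{prop:morel}(1), so $M[n]$ is $\A^1$-local, a contradiction. All the relative homotopy sheaves are therefore torsion. Since the sheaves $\pi_n\cK$ are rational, the theorem follows.
\end{proof}

\section{Classifying reductive torsors over affine schemes}\label{sec:main}

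We now combine the last three sections.

\begin{theorem}\label{thm:main}
Let $R$ be an $\FF_p$-algebra and $G$ a split reductive group.
\begin{enumerate}[label=(\roman*)]
\item Two $G$-torsors $P$ and $Q$ over $R$ become isomorphic on an étale cover if and only if $c_P=c_Q$.
\item For every graded ring homomorphism $\gamma\colon\cI_G\to K_0(R)\otimes\Q$, there is a $G$-torsor $P$ on an étale cover such that $c_P$ is the pullback of $\gamma$.
\end{enumerate}
\end{theorem}

Suppose first that $G$ is simply connected and semisimple. Let $\cF$ be the homotopy fibre of $c\colon\cB\to\cK$. It is connected. By Theorem \ref{thm:rational}, for $n\geq1$ there are exact sequences
\begin{equation}\label{eq:fibre}
0\to\pi_{n+1}\cB\otimes\Q/\Z\to\pi_n\cF\to(\pi_n\cB)_{\mathrm{tors}}\to0.
\end{equation}
So each $\pi_n\cF$ is a strictly invariant torsion sheaf.

\begin{lemma}\label{lem:fibre}
For every $n\geq1$, the sheaf $\pi_n\cF$ is effaceable in degrees $n$ and $n+1$.
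\end{lemma}
\begin{proof}
Degrees at least $3$ are covered by Proposition \ref{prop:efface}(2). The sheaf $\pi_2\cB$ is the degree zero part of a homotopy module. So are $(\pi_2\cB)_{\mathrm{tors}}$ and $\pi_1\cF=\pi_2\cB\otimes\Q/\Z$, which are therefore covered by Proposition \ref{prop:efface}(1). By \eqref{eq:fibre}, it remains to show that the torsion sheaf $M=\operatorname{coker}(\pi_3\cB\to\pi_3\cK)$ is effaceable in degree $2$.

Only the factors with $d_i\leq3$ contribute to $\pi_3\cK$, so
\[
\pi_3\cK=(\KM_3\otimes\Q)^{\oplus s}\oplus\mathcal H^1(\Q(2))^{\oplus s'}
\]
for some $s,s'$. Let $M'\subseteq M$ be the image of the first summand. The contraction of $\mathcal H^1(\Q(2))$ is $\mathcal H^0(\Q(1))=0$. Hence $M/M'$ has zero contraction, and it has no higher cohomology by Proposition \ref{prop:morel}(2).

The group $\Hom(\KM_3,M)$ embeds in $\Hom(\KMW_3,M)=M_{-3}(k)$, which is torsion. So for some $m>0$, the surjection $(\KM_3\otimes\Q)^{\oplus s}\to M'$ kills the image of $m(\KM_3)^{\oplus s}$. Thus $M'$ is a quotient of $(\KM_3\otimes\Q/m\Z)^{\oplus s}$, and Proposition \ref{prop:efface}(3) applies.
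\end{proof}

\begin{proposition}\label{prop:admissible}
Let $G$ be the product of a split torus and a simply connected semisimple group, and let $U$ be a smooth affine $k$-variety.
\begin{enumerate}[label=(\roman*)]
\item Two Nisnevich locally trivial $G$-torsors on $U$ with the same characteristic classes become isomorphic on an admissible cover.
\item Every graded ring homomorphism $\cI_G\to K_0(U)\otimes\Q$ is realized by a $G$-torsor on an admissible cover.
\end{enumerate}
\end{proposition}
\begin{proof}
We may treat the factors of $G$ separately. For $\Gm$, we need that torsion line bundles become trivial, and that all line bundles acquire $m$-th roots, on admissible covers. For the part prime to $p$, the first statement follows from Kummer theory and the second from Corollary \ref{cor:chow}. Frobenius gives both statements for the $p$-part.

Let $G$ be simply connected and semisimple. Since $\cK$ is simply connected, the Moore--Postnikov tower
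\[
\cB\to\cdots\to\cB_2\to\cB_1\to\cB_0=\cK
\]
consists of principal fibrations: $\cB_n$ is the homotopy fibre of a map $\cB_{n-1}\to K(\pi_n\cF,n+1)$ (see \cite[\S6]{AF}). The obstruction to lifting an element of $[U,\cB_{n-1}]$ to $[U,\cB_n]$ lies in $H^{n+1}(U,\pi_n\cF)$, and the group $H^n(U,\pi_n\cF)$ acts transitively on the lifts. The obstruction and the action are natural in $U$.

By Lemma \ref{lem:fibre}, every element of $[U,\cB_{n-1}]$ therefore lifts on an admissible cover, and any two lifts agree on an admissible cover. For $n>\dim U$ we have $[U,\cB]=[U,\cB_n]$, because the Nisnevich cohomological dimension of $U$ is at most $\dim U$. Covers preserve dimension, so finitely many steps prove both assertions.
\end{proof}

The next lemma removes the assumption of local triviality. Recall that a torsor under a Borel subgroup $B\supseteq T$ over an affine scheme reduces to $T$, since the twisted unipotent radical is filtered by vector bundles.

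\begin{lemma}\label{lem:torus}
Let $G$ be split reductive. Every $G$-torsor $P$ on a smooth affine $k$-variety $U$ reduces to $T$ on an étale cover.
\end{lemma}
\begin{proof}
By \cite[Theorem 6.3]{GLL}, a projective, flat, local complete intersection morphism over an affine base, with nonempty fibres of constant dimension, has a section over a syntomic cover. Apply this to $P/B\to U$. The cover is affine, so $P/T$ also has a section over it. As $P/T\to U$ is smooth and affine, Theorem \ref{thm:moving} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition in (i) is necessary, because pullback to an étale cover is injective on $K_0\otimes\Q$. We prove its sufficiency, together with (ii), in three steps. In the first two, $U=\Spec R$ is a smooth $k$-variety.

\emph{Step 1: admissible covers.} Choose a central isogeny $G'\to G$, with $G'$ as in Proposition \ref{prop:admissible}. It induces an isomorphism $\cI_G\cong\cI_{G'}$ and an isogeny of maximal tori $T'\to T$. Some power map $T\to T$ factors through $T'$, and line bundles acquire roots on admissible covers. By Lemma \ref{lem:torus}, every $G$-torsor on $U$ is thus induced from a $T'$-torsor on an admissible cover. In particular it is induced from a Zariski locally trivial $G'$-torsor with the same characteristic classes. Proposition \ref{prop:admissible} for $G'$ now gives (i) and (ii) for $G$, with admissible covers in place of étale covers.

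\emph{Step 2: étale covers.} In (i), the scheme $\mathrm{Isom}(P,Q)$ is smooth and affine over $U$. It has a section over an admissible cover, and hence over an étale cover by Theorem \ref{thm:moving}.

In (ii), let $P$ be a torsor realizing $\gamma$ on an admissible cover $V$, and embed $V$ in $\A^n_U$. By Proposition \ref{prop:hensel}, $P$ extends to an affine étale neighborhood $Z$ of $V$. Since $\cI_G$ is finitely generated, we can choose $Z$ so that the extension still realizes $\gamma$. The smooth affine $U$-scheme $Z$ has a section over $V$, and hence over an étale cover. Pull the torsor back along that section.

\emph{Step 3: arbitrary rings.} Torsors, their isomorphisms, étale covers and $K_0$ are all compatible with filtered colimits of rings. So the theorem holds for filtered colimits of smooth $k$-algebras.

Let $R$ be any $k$-algebra. Write it as a quotient of a polynomial algebra, and let $R'$ be the henselization of that algebra along the kernel. Then $R'$ is a filtered colimit of smooth $k$-algebras. By Proposition \ref{prop:hensel}, the data and hypotheses of (i) and (ii) lift to $R'$. The conclusions over $R'$ restrict to $R$.

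Finally, let $R$ be an $\FF_p$-algebra. Apply the result to $R\otimes k$. The conclusions descend to $R\otimes\FF_q$ for some $q$, and $\Spec(R\otimes\FF_q)$ is an étale cover of $\Spec R$.
\end{proof}

\section{Étale extending torsors over affine schemes}\label{sec:extension}

We start with split reductive groups.

\begin{theorem}\label{thm:criterion}
Let $X$ be a normal integral affine variety over a field of characteristic $p$, $X^\circ\subseteq X$ a nonempty affine open set, and $P$ a torsor on $X^\circ$ under a split reductive group $G$. The following are equivalent.
\begin{enumerate}
\item $P$ étale extends to $X$.
\item The pullback of $P$ extends to some cover of $X$.
\item The image of $c_P$ lies in the image of $K_0(X)\otimes\Q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). Assume (2), and let $Q$ be an extension on a cover $Y$. We may assume that $Y$ is the normalization of $X$ in a finite normal field extension, with automorphism group $\Gamma$. We have
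\[
K_0(X)\otimes\Q=(K_0(Y)\otimes\Q)^\Gamma,
\]
and likewise over $X^\circ$. Indeed, rational $K$-theory of $\FF_p$-algebras agrees with rational homotopy $K$-theory \cite{Wei}, which satisfies qfh descent by \cite{Cis} and \cite[\S3.3 and Theorem 14.3.4]{CD}. For $f\in\cI_G$, the $\Gamma$-average of $c_Q(f)$ therefore descends to a class on $X$ that restricts to $c_P(f)$. This proves (3).

Assume (3). As $\cI_G$ is a polynomial ring, $c_P$ lifts to a graded ring homomorphism $\gamma\colon\cI_G\to K_0(X)\otimes\Q$. By Theorem \ref{thm:main}(ii), a torsor $Q$ on a connected étale cover $X'\to X$ realizes $\gamma$. By Theorem \ref{thm:main}(i), $P$ and $Q$ become isomorphic on a connected étale cover of $X'\times_XX^\circ$. The normalization $Y$ of $X$ in this cover maps to $X'$, and $Q|_Y$ is the required extension.
\end{proof}

For groups that are not smooth we need one more step. Let $X=\Spec A$ be a regular integral $\FF_p$-scheme and $X^\circ$ a nonempty affine open set. Its complement is empty or of pure codimension one, so it is defined by an invertible ideal $I$. Let $\widetilde X^\circ$ be the universal cover of $X^\circ$, that is, the limit of its pointed connected étale covers. Let $\widetilde X=\Spec\widetilde A$ be the normalization of $X$ in $\widetilde X^\circ$. A torsor under an affine algebraic group étale extends to $X$ if and only if its pullback extends to $\widetilde X$.

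The next lemma extends to higher dimension the Artin--Schreier approximation in \cite[\S2]{Bas}. The same argument is familiar from the theory of perfectoid rings.

\begin{lemma}\label{lem:perf}
Let $G$ be a flat affine $X$-group scheme of finite type. If a $G$-torsor on $\widetilde X^\circ$ extends to the perfection $\widetilde X_\perf$ after pullback, then it extends to $\widetilde X$.
\end{lemma}
\begin{proof}
We claim that $\widetilde A/I^N\widetilde A\to\widetilde A_\perf/I^N\widetilde A_\perf$ is bijective for every $N$. It is injective because $\widetilde A$ is normal and $I$ is locally principal. For surjectivity, it suffices to show that every $a\in\widetilde A$ is a $p$-th power modulo $J\widetilde A$, for every power $J$ of $I$.

Let $t_1,\dots,t_m$ generate $J$. As $J$ is invertible, the $t_i^p$ generate $J^p$. So $\sum t_i^pu_i=1$ for some $u_i\in J^{-p}\subseteq\cO(X^\circ)$. Solve $y_i^p-y_i=u_ia$ in $\cO(\widetilde X^\circ)$ and put $x_i=t_iy_i$. Then
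\[
x_i^p-t_i^{p-1}x_i=t_i^pu_ia\in\widetilde A.
\]
Hence $x_i\in\widetilde A$ and $(\sum x_i)^p\equiv a$ modulo $J\widetilde A$. This proves the claim.

An extension of a given torsor, together with its identification over the open set, has no nontrivial automorphisms. So the extensions to $\widetilde X$, and those to $\widetilde X_\perf$, form two Zariski sheaves of sets on $X$. On an affine open set where $I=(t)$, Beauville--Laszlo gluing \cite[\S2.2]{BC} identifies each set with the set of extensions over the corresponding $t$-adic completion. By the claim the two completions coincide, so the two sheaves are isomorphic.
\end{proof}

\begin{theorem}\label{thm:regular}
Let $F$ be a field of characteristic $p$ and $G$ a connected affine $F$-group scheme of finite type. Let $X$ be a regular integral affine $F$-scheme and $X^\circ\subseteq X$ a nonempty affine open set. Then every $G$-torsor $P$ on $X^\circ$ étale extends to $X$.
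\end{theorem}
\begin{proof}
By Lemma \ref{lem:perf}, it suffices to extend $P$ to $\widetilde X_\perf$. Since $\widetilde A$ contains $F^{\mathrm{sep}}$, this scheme maps to the $\overline F$-scheme $X_1=(X\otimes_FF^{\mathrm{sep}})_\perf$. Let $X_1^\circ$ be the preimage of $X^\circ$ in $X_1$.

The group $H=(G_{\overline F})_{\mathrm{red}}$ is smooth and connected. The map $P/H\to X_1^\circ$ is a finite universal homeomorphism onto a perfect scheme, so it has a section. Thus $P$ reduces to an $H$-torsor $P_H$ on $X_1^\circ$.

Let $H'=H/R_u(H)$, a split reductive group, and let $P'$ be the $H'$-torsor induced by $P_H$. By McNinch \cite{McN}, $R_u(H)$ has a filtration by normal subgroups of $H$ whose quotients are vector groups with linear $H$-action. The twists of these quotients are vector bundles, which have no higher cohomology on affine schemes. By dévissage, as in \cite[\S1.1]{Bas}, the map $H^1(S,H)\to H^1(S,H')$ is bijective for every affine $\overline F$-scheme $S$. It therefore suffices to extend $P'$ to $\widetilde X_\perf$.

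The ring $\cO(X_1)$ is a filtered colimit of regular $A$-algebras, so $K_0(X_1)\to K_0(X_1^\circ)$ is surjective. Hence $c_{P'}$ lifts to a graded ring homomorphism $\gamma\colon\cI_{H'}\to K_0(X_1)\otimes\Q$. Every étale cover of $\widetilde X^\circ$ has a section. By normality the same holds for $\widetilde X$, and then it holds for both perfections. By Theorem \ref{thm:main}(ii), some $H'$-torsor on $\widetilde X_\perf$ realizes $\gamma$. By Theorem \ref{thm:main}(i), its restriction to $\widetilde X^\circ_\perf$ is isomorphic to the pullback of $P'$.
\end{proof}

\begin{remark}\label{rem:sharp}
The example in the introduction shows that regularity is needed.

The cone in that example is a double cover of $\A^3=\Spec F[x,y,u+v]$, étale where $(u-v)^2=(u+v)^2-4xy$ is nonzero. Over this open set, the double cover and the line bundle $L$ define a torsor under $\Gm^2\rtimes\Z/2$. If it extended to a normal cover of $\A^3$, which we may take to dominate the cone, then the induced $\Z/2$-torsor would be trivial and $L$ would extend. So connectedness is needed.

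Finally, let $X=\A^3$ and $X^\circ=X\setminus\{0\}$. By purity, a normal cover of $X$ that is étale over $X^\circ$ is étale. The kernel of $(x,y,z)\colon\cO^3\to\cO$ is reflexive and not locally free, and it remains so on étale covers. Its restriction to $X^\circ$ is thus a vector bundle that does not étale extend. So the affineness of $X^\circ$ is needed.
\end{remark}

\section{Consequences for isotriviality and vector bundles}\label{sec:consequences}

Throughout this section, $R$ is an arbitrary $\FF_p$-algebra and $G$ is split reductive.

\begin{corollary}
A $G$-torsor $P$ over $R$ is isotrivial if and only if $[P\times^GV]-\dim V$ is torsion in $K_0(R)$ for every representation $V$. In particular, every $G$-torsor on an affine open subset of a projective space over a field of characteristic $p$ is isotrivial.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:classes}, the condition says that $P$ has the characteristic classes of the trivial torsor. Apply Theorem \ref{thm:main}(i). On an affine open subset of a projective space, the Chow groups of positive codimension are torsion.
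\end{proof}

This includes Laurent polynomial rings, and so gives a characteristic $p$ analogue of the isotriviality theorem of \cite{GP}. Taking $G=\mathrm{GL}_n$, we obtain cancellation and splitting theorems with no stable range condition.

\begin{corollary}
Let $E$ and $E'$ be projective $R$-modules of rank $n$.
\begin{enumerate}
\item If $E$ and $E'$ are stably isomorphic, then they become isomorphic on an étale cover.
\item $E$ acquires a free direct summand of rank $m$ on an étale cover if and only if its rational Chern classes $c_i(E)$ vanish for $i>n-m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Theorem \ref{thm:main}(i), since Chern classes depend only on the class in $K_0$. In (2), the condition is necessary because étale covers are injective on $K_0\otimes\Q$. If it holds, Theorem \ref{thm:main}(ii) gives a bundle $E''$ of rank $n-m$ on an étale cover with the same Chern classes as $E$. By Theorem \ref{thm:main}(i), $E\cong E''\oplus\cO^m$ on a further étale cover.
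\end{proof}

Finally, torsors are homotopy invariant up to étale covers, even over singular rings.

\begin{corollary}
Every $G$-torsor over $R[t_1,\dots,t_n]$ becomes isomorphic, on an étale cover of $\A^n_R$, to the pullback of its restriction to the origin.
\end{corollary}
\begin{proof}
We have $K_0(R[t_1,\dots,t_n])\otimes\Q=K_0(R)\otimes\Q$ by \cite{Wei}. So the two torsors have the same characteristic classes, and Theorem \ref{thm:main}(i) applies.
\end{proof}

\end{document}
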